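# Equality and sharp stability in the Rogers–Brascamp–Lieb–Luttinger inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all cases of equality in the Rogers–Brascamp–Lieb–Luttinger inequality, in every dimension and with no hypothesis on the measures of the sets. This proves a conjecture of Christ and Flock and solves a problem of Christ and O'Neill. For all connected admissible data we also prove a stability inequality and find its optimal exponent. For the borderline Riesz–Sobolev inequality in $\mathbb R^d$, $d\ge2$, that exponent is $d+3$. The main new tool is a sharp stability theorem for the Brunn–Minkowski inequality in which only most sums are controlled.

## 1. Introduction

Let $a_1,\dots,a_N$ be nonzero vectors spanning $\mathbb R^m$. For sets $E_j\subset\mathbb R^d$ of finite positive measure, put
$$\Phi(\mathbf E)=\big|\{X\in\mathbb R^{d\times m}: Xa_j\in E_j\text{ for all }j\}\big|.$$
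Let $E_j^*$ be the centered ball with $|E_j^*|=|E_j|$. Rogers [R] and Brascamp, Lieb and Luttinger [BLL] proved that
$$\delta(\mathbf E):=\Phi(\mathbf E^*)-\Phi(\mathbf E)\ge0 .$$

We identify sets that differ by null sets. Multiplying $a_j$ and $E_j$ by the same nonzero scalar does not change $\Phi$. So, unless stated otherwise, **we normalize $E_j^*=B$, the unit ball**. Put
$$Q=\operatorname{conv}\{\pm a_1,\dots,\pm a_N\}.$$
The data are *admissible*, in the sense of [CF, C1, CO], exactly when every $a_j$ lies on $\partial Q$.

A spanning family is *connected* if it is not contained in the union of two complementary nonzero subspaces. Every spanning family splits uniquely into connected components whose spans form a direct sum, and $\Phi$ factors accordingly.

### Previous results

- Burchard [B] found the cases of equality for $N=m+1$, which includes the Riesz–Sobolev inequality.
- Christ and Flock [CF] treated admissible data with $d=1$ and $m=2$, where $N>m$ and any $m$ vectors are independent. The maximizers are compatibly centered intervals. They conjectured the same for all $m$.
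- Christ [C1] proved uniqueness and quadratic stability for $d=1$ under two further hypotheses. One is *strict admissibility*, which requires the $\pm a_j$ to be distinct vertices of $Q$. The other is *genericity*, which requires $Q$ to be simplicial.
- Christ and O'Neill [CO], extending [C2], treated strictly admissible data for $d\ge2$. The maximizers are ellipsoids, and quadratic stability holds. They state as an open problem the determination of the maximizers for the remaining admissible data.

### All cases of equality

Let $V_\alpha$ be the spans of the connected components of the *vertex set* of $Q$. We call them *blocks*. Thus $\mathbb R^m=\bigoplus V_\alpha$, and the norm with unit ball $Q$ is the sum of its restrictions to the blocks. If $\dim V_\alpha=1$, fix one $a_j$ that is a vertex in $V_\alpha$, and call it $e_\alpha$. Write
$$a_j=\sum_\alpha\lambda_{j\alpha}b_{j\alpha},\qquad b_{j\alpha}\in V_\alpha\cap\partial Q,$$
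with $b_{j\alpha}=e_\alpha$ if $\dim V_\alpha=1$, and $\lambda_{j\alpha}\ge0$ otherwise. Let $G^\circ$ denote the set of Lebesgue density points of $G$.

**Theorem A.** *For arbitrary data, $\delta(\mathbf E)=0$ if and only if there are $Z\in\mathbb R^{d\times m}$ and measurable sets $G_\alpha$ with $|G_\alpha|=|B|$ such that*

1. *$G_\alpha$ is a centered ellipsoid whenever $\dim V_\alpha\ge2$;*
2. *$E_j\supset Za_j+\sum_\alpha\lambda_{j\alpha}G_\alpha^\circ$ for every $j$, up to a null set.*

By the layer-cake formula, this also decides equality for nonnegative functions when the symmetrized integral is finite: almost every tuple of level sets must give equality.

### Sharp stability

Suppose now that $m\ge2$ and the family is connected and admissible. There are three types, each with a class $\mathcal K$ of convex bodies of volume $|B|$.

- **Type I.** $Q$ has more than $2m$ vertices. Then $\mathcal K$ consists of the centered ellipsoids.
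- **Type II.** $Q$ has $2m$ vertices, and some facet $F$ has all $a_j\in F\cup(-F)$. We change signs so that all $a_j\in F$. Then $\mathcal K$ consists of all convex bodies.
- **Type III.** $Q$ has $2m$ vertices and no such facet exists. Then $\mathcal K$ consists of the origin-symmetric convex bodies.

Let $\mathcal M$ be the set of tuples $(K+Za_j)_j$ with $K\in\mathcal K$ and $Z\in\mathbb R^{d\times m}$. The distance between tuples is $\max_j|E_j\triangle E_j'|$.

Let $n_j$ be the dimension of the smallest face of $Q$ containing $a_j$, and let $n^*=\max n_j$. Let $n_*$ be the least $n\ge0$ for which the subfamily $\{a_j:n_j\le n\}$ is connected and has the same type as the whole family. Put
$$\beta(n)=1+\frac{n(d+1)}2,\qquad 
\gamma=\begin{cases}\max\{\beta(n^*),\,2\},&d=1,\\ \max\{\beta(n^*),\,2\beta(n_*)\},&d\ge2.\end{cases}$$

**Theorem B.** *For connected admissible data with $m\ge2$, the set of maximizers is exactly $\mathcal M$. There is $c>0$, depending only on $d$ and the $a_j$, such that*
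$$\delta(\mathbf E)\ge c\operatorname{dist}(\mathbf E,\mathcal M)^\gamma .$$
*For every such family, the inequality fails with any smaller exponent.*

Some consequences follow.

- The families in [CF] are connected, so the case $d=1$ proves the Christ–Flock conjecture. It also removes the genericity hypothesis from [C1].
- The case $d\ge2$, applied to each component, solves the problem of [CO].
- The borderline Riesz–Sobolev inequality has type II and $n_*=n^*=1$. Its optimal exponent is $d+3$ for $d\ge2$.
- The forms $x,\ y,\ \frac{x+y}2,\ \frac{x-y}2$ have type III. Their maximizers are exactly the compatible translates of a centrally symmetric convex body.

The main ingredient in Theorem B is the following.

**Theorem C.** *Fix $d,n\ge1$ and positive $\lambda_0,\dots,\lambda_n$ with sum $1$. Let $A_0,\dots,A_n\subset\mathbb R^d$ have measure $1$, and let $Y_i$ be independent and uniform on $A_i$. Suppose that $0<\eta\le1$ and that a measurable set $C$ satisfies*
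$$|C|\le1+\eta,\qquad \mathbb P\Big(\sum\lambda_iY_i\notin C\Big)\le\eta^{\beta(n)} .$$
*Then there are a convex body $K$ of volume $1$ and points $x_i$ such that*
$$\max_i|A_i\triangle(K+x_i)|+\Big|C\triangle\Big(K+\sum\lambda_ix_i\Big)\Big|\lesssim\sqrt\eta .$$
*For $d=1$ the bound improves to $O(\eta)$. For $d\ge2$, neither $\beta(n)$ nor the square root can be improved.*

When *every* sum lies in $C$, this estimate is due to Figalli, van Hintum and Tiba [FHT]. They also obtain containment in $K$ and the optimal dependence on the weights, which we do not. Our proof does not use their theorem. For related one-dimensional results see [SX, T].

Our constants come partly from compactness and are not explicit.

## 2. Preliminaries

Implied constants may depend on $d$ and on the fixed vectors or weights. Besides classical convexity, we use the following results.

**(T1)** [FMP] Convex bodies $K,L\subset\mathbb R^m$ of volume $1$ satisfy $|\frac{K+L}2|-1\gtrsim\min_z|K\triangle(L+z)|^2$.

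**(T2)** [HST] Fix $d\ge2$ and $t\in(0,1)$. If $A\subset\mathbb R^d$ is compact and $\Delta=|(tA+(1-t)A)\setminus A|$ is a sufficiently small fraction of $|A|>0$, then $|\operatorname{conv}A\setminus A|\lesssim\Delta$.

**(T3)** [T, Theorem 1.1] For subsets $U,U'$ of a circle of length $t$, and $0\le s\le\min(|U|,|U'|)$,
$$\int\min(1_U*1_{U'},s)\ge s\min(|U|+|U'|-s,\ t).$$

**(T4)** [O, Chapter 4] Any two members of a connected family lie in a common *circuit*, that is, a minimal dependent subfamily.

An $L^1$-convergent sequence of convex bodies of fixed volume is bounded. By Blaschke selection, $\mathcal M$ is therefore closed.

The next lemma is a form of Christ's reduction to the perturbative case [C1, C2]. The measures $|E_j|$ are arbitrary but fixed.

**Lemma 1.** *Let $D$ be a $1$-Lipschitz function of tuples with $D(\mathbf E^*)=0$. If $D(\mathbf E)>\varepsilon_0>0$ and $\kappa>0$, there is a tuple $\mathbf E'$ with the same measures such that $\varepsilon_0/2\le D(\mathbf E')\le\varepsilon_0$ and $\Phi(\mathbf E')\ge\Phi(\mathbf E)-\kappa$.*

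*Proof.* By [BLL], simultaneous Steiner symmetrization does not decrease $\Phi$, and finitely many symmetrizations bring $\mathbf E$ arbitrarily close to $\mathbf E^*$. Before each one, approximate the sets by finite unions of boxes, with the same measures and with an edge parallel to the direction of symmetrization. The total error can be made arbitrarily small, since $\Phi$ is Lipschitz and symmetrization is an $L^1$ contraction.

For such unions, the symmetrization is reached by the continuous sliding of intervals in [BLL], along which $\Phi$ does not decrease. We obtain a chain of tuples with arbitrarily small steps, and one of its members has the required properties. ∎

Thus a stability inequality for a bounded distance $D$ need only be proved when $D$ is small.

## 3. The rigid case

Call the family *rigid* if $m\ge2$, it is connected, and the $\pm a_j$ are $2N$ distinct vertices of $Q$. Then any two $a_j$ are independent, and any $N-1$ of them span. There are also linear functionals $\varphi_j$ with $\varphi_j(a_j)=1>|\varphi_j(a_i)|$ for $i\neq j$.

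In this section we allow $E_j^*=r_jB$ with $r_j$ near $1$. Put
$$D(\mathbf E)=\inf_{T\in SL_d,\ Z}\ \max_j|E_j\triangle(TE_j^*+Za_j)|.$$

**Proposition 2.** *For a rigid family, $\delta\gtrsim D^2$ when all $r_j=1$. If $d=1$, this holds uniformly for all $r_j$ near $1$.*

For $d\ge2$ this is the theorem of [CO]. We give a short proof for all $d$, following the expansion and slicing strategy of [C1, C2, CO]. Put
$$f_j=1_{E_j}-1_{r_jB},\qquad \omega_j(x)=\min(1,\big||x|-r_j\big|),\qquad W=\sum_j\int|f_j|\,\omega_j .$$
Since $|f_j|\le1$, we have $W\gtrsim\max\|f_j\|_1^2$. By multilinearity,
$$-\delta=\sum_{\Gamma\ne\emptyset}\Phi_\Gamma,\qquad \Phi_\Gamma=\int\prod_{j\in\Gamma}f_j(Xa_j)\prod_{j\notin\Gamma}1_{r_jB}(Xa_j)\,dX .$$
If $\Gamma'\subset\Gamma$ indexes independent vectors, completing them to a basis gives $|\Phi_\Gamma|\lesssim\prod_{j\in\Gamma'}\|f_j\|_1$.

**Lemma 3.** *We have $\sum_j\Phi_{\{j\}}\le-cW$. Consequently $W\lesssim\delta+\max\|f_j\|_1^2$.*

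*Proof.* Let $P=\{X:Xa_i\in r_iB\text{ for }i\ne j\}$ and $P_x=\{X\in P:Xa_j=x\}$. Then $\Phi_{\{j\}}=\int k_jf_j$, where $k_j(x)$ is a constant times the volume of $P_x$. The function $k_j$ is radial and log-concave.

First let all $r_i=1$, and fix a unit vector $e$. For $t$ slightly larger than $1$, the matrix $te\otimes\varphi_j$ is interior to $P$. Hence $k_j(te)>0$.

Suppose $k_j(e)=k_j(0)$. Since $P_0\supset\frac12(P_e+P_{-e})$, the equality case of Brunn–Minkowski gives a matrix $Y$ with $Ya_j=e$ and $P_{te}=P_0+tY$ for $|t|\le1$. For $i\ne j$, the matrix $e\otimes\varphi_i$ lies in some $P_{te}$ with $|t|<1$. Hence $|e\pm sYa_i|\le1$ for small $s$, which forces $Ya_i=0$. These $a_i$ span, so $Y=0$, a contradiction.

Thus there are $t_0<1<t_1$ with $k_j(t_0e)<k_j(0)$ and $k_j(t_1e)>0$. These inequalities persist for $r_i$ near $1$. By log-concavity, $k_j(x)-k_j(r_je)$ is at least $c\,\omega_j(x)$ inside $r_jB$ and at most $-c\,\omega_j(x)$ outside. Since $\int f_j=0$, the lemma follows. ∎

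Let $d\theta$ be surface measure on $S^{d-1}$, or counting measure if $d=1$.

**Lemma 4.** *Consider a sequence with $r_j\to1$, $\varepsilon\to0$, $\|f_j\|_1\lesssim\varepsilon$ and $W\lesssim\varepsilon^2$. Along a subsequence, $f_j/\varepsilon\to F_j\,d\theta$ against bounded continuous functions, where $F_j\in L^1(S^{d-1})$ has mean zero. Moreover,*
$$\sum_{|\Gamma|\ge2}\Phi_\Gamma=\varepsilon^2\mathcal H(F)+o(\varepsilon^2)$$
*for a quadratic form $\mathcal H$ that does not depend on the sequence.*

*Proof.* The mass of $|f_j|/\varepsilon$ on $\{\omega_j>\Lambda\varepsilon\}$ is $O(1/\Lambda)$. So a subsequence converges to a measure $\nu_j$ on the sphere, and $\nu_j(U)\lesssim\Lambda|U|+1/\Lambda$ for all open $U\subset S^{d-1}$ and all $\Lambda$. Thus $\nu_j\ll d\theta$, which gives the first assertion.

Suppose $a_l=sa_i+ta_j$ with $i,j,l$ distinct, so that $st\ne0$. Then
$$(\nu_i\otimes\nu_j)\{(x,y):|sx+ty|=1\}=0.\tag{1}$$
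For $d\ge2$ this follows from absolute continuity. For $d=1$, a solution with $x,y\in\{\pm1\}$ would make three distinct vertices of $Q$ collinear.

Now $\Phi_{\{i,j\}}=\iint M_{ij}(x,y)f_i(x)f_j(y)$, where $M_{ij}$ is a bounded fiber volume. By dominated convergence, $M_{ij}$ is jointly continuous in $x,y$ and the radii, except where $|sx+ty|=r_l$ for a relation as above. By (1), $\varepsilon^{-2}\Phi_{\{i,j\}}$ converges to a fixed bilinear form in $F_i,F_j$.

Terms of rank at least $3$ are $O(\varepsilon^3)$. A term of rank $2$ with $|\Gamma|\ge3$ is at most a constant times $\iint|f_i(x)f_j(y)f_l(sx+ty)|$. The region $\omega_l(sx+ty)>\kappa$ contributes $O(\varepsilon^3/\kappa)$. By (1), the upper limit of $\varepsilon^{-2}$ times the rest tends to $0$ with $\kappa$. ∎

*Proof of Proposition 2.* If it fails, Lemma 1 gives a sequence with $0<\varepsilon=D\to0$, $\delta=o(\varepsilon^2)$ and $r_j\to1$, where $r_j=1$ if $d\geq 2$. After a symmetry, $\|f_j\|_1\le2\varepsilon$, so Lemmas 3 and 4 apply. We claim that
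$$F_j(\theta)=\theta\cdot S\theta+\theta\cdot Za_j\tag{2}$$
for a traceless symmetric matrix $S$ and some $Z$.

Given (2), replace $E_j$ by $e^{-\varepsilon S}(E_j-\varepsilon Za_j)$. This preserves $\delta$, $D$ and the bound $\|f_j\|_1\lesssim\varepsilon$, and the new limits $F_j$ vanish. The two lemmas then give $\delta\ge cW-o(\varepsilon^2)\gtrsim\varepsilon^2$, a contradiction.

**Proof of (2) for $d=1$.** Put $v_j=\int_0^\infty f_j$ and $I_j=r_jB+v_j$. The tuple $\mathbf I$ has the same limits $F_j(\pm1)=\pm\lim v_j/\varepsilon$. Its linear terms are at least those of $\mathbf E$, because $k_j$ is monotone on each half-line. Hence $\delta(\mathbf I)=o(\varepsilon^2)$.

Let $P(v)=\{x:|x\cdot a_j-v_j|\le r_j\text{ for all }j\}$. Then $P(-v)=-P(v)$ and $P(0)\supset\frac12(P(v)+P(-v))$. By (T1), there is $z\in\mathbb R^m$ such that $v'_j=v_j-z\cdot a_j$ satisfies
$$|P(v')\triangle P(-v')|=o(\varepsilon).$$
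Necessarily $z\to0$. Every constraint defines a facet of the limiting polytope, so the left side is $\gtrsim|v'|$. Thus $v'=o(\varepsilon)$, which gives (2) and completes the case $d=1$.

**Proof of (2) for $d\ge2$.** Fix a unit vector $u$ and a bounded continuous odd function $\psi$ with $\psi(t)=t$ on $[-2,2]$. For $y\in u^\perp$ with $|y|\le\frac12$, put
$$h(y)=\sqrt{1-|y|^2},\qquad e_j(y)=\int|f_j(y+tu)|\,dt,\qquad g_j(y)=\int\psi(t)f_j(y+tu)\,dt.$$
Since $\omega_j(y+tu)\gtrsim\min(1,||t|-h|)$, we have $\int\min(e_j,e_j^2)\,dy\lesssim W\lesssim\varepsilon^2$.

For linear $Y:\mathbb R^m\to u^\perp$, let $\delta(Y)$ be the one-dimensional deficit of the slices of the $E_j$ over $y_j=Ya_j$. Its integral is the gain in $\Phi$ under Steiner symmetrization, so $\int\delta(Y)\,dY\le\delta$.

Fix a small $\kappa>0$. Let $U=\{Y:|Ya_j|<\kappa\text{ for all }j\}$ and $\bar e=\max e_j(y_j)$. If $Y\in U$ and $\bar e\le\kappa$, the case $d=1$ applies to the slices. They are within $O(\sqrt{\delta(Y)})$ of intervals of lengths $2h(y_j)+O(\bar e)$, with centers $z\cdot a_j=O(\bar e)$. Hence, for every relation $\sum b_ja_j=0$,
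$$\Big|\sum_jb_j\frac{g_j(y_j)}{h(y_j)}\Big|\lesssim_b\sqrt{\delta(Y)}+\min(\bar e,\bar e^2).$$
This holds trivially if $\bar e>\kappa$. The integral of the right side over $U$ is $o(\varepsilon)$. Passing to weak limits gives
$$\sum_jb_jc_j(Ya_j)=0\ \text{ a.e. on }U,\qquad c_j(y):=\frac{F_j(y+hu)-F_j(y-hu)}{h}.\tag{3}$$

The mean-zero tuples satisfying (3) for all $u$ and $b$ form a closed, rotation-invariant subspace of $(L^1)^N$. The tuples of the form (2) form a closed subspace too. By convolution on $SO(d)$, we may therefore assume that the $F_j$ are smooth.

Take $b$ supported on a circuit containing $i$ and $j$. Differentiating (3) gives $\sum_l b_l\nabla c_l(Ya_l)\otimes a_l=0$. A circuit has only one relation up to scale, so $\nabla c_i(Ya_i)=\nabla c_j(Ya_j)$. The two arguments vary independently. Hence all the $c_j$ are affine near $0$, with a common gradient.

Parametrize a great circle by arclength $s$. Write $F_j=F_o+F_e$, the odd and even parts under $\theta\mapsto-\theta$. Taking $u$ to be the point with parameter $s$, we get for small $t$
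$$F_o(s+t)+F_o(s-t)=\xi(s)\cos t,\qquad F_e(s+t)-F_e(s-t)=\zeta(s)\sin2t .$$
So $F_o''+F_o=0$ and $F_e'''+4F_e'=0$. The $1$-homogeneous extension of $F_o$ is linear on each plane, hence linear. The $2$-homogeneous extension of $F_e$ is quadratic on each plane, hence quadratic by the parallelogram law.

Thus $F_j=\theta\cdot S_j\theta+p_j\cdot\theta$ with $S_j$ symmetric and traceless, and $c_j(y)=4y\cdot S_ju+2p_j\cdot u$. The gradients agree, so every $u$ is an eigenvector of $S_i-S_j$. Hence $S_i=S_j$. Finally, (3) at $Y=0$ gives $\sum b_jp_j=0$ for every relation, so $p_j=Za_j$. ∎

## 4. Proof of Theorem A

For each block choose a set $J_\alpha$ of indices representing each pair of opposite vertices in $V_\alpha$ exactly once, using $e_\alpha$ if $\dim V_\alpha=1$. Put
$$\Omega_\alpha=\{X\in\operatorname{Hom}(V_\alpha,\mathbb R^d):Xa_j\in E_j\text{ for }j\in J_\alpha\},\qquad\Omega=\prod_\alpha\Omega_\alpha .$$
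For centered balls the other constraints are redundant. Therefore
$$\Phi(\mathbf E)\le|\Omega|\le\Phi(\mathbf E^*).\tag{4}$$

Equality holds on the right exactly when each $\Omega_\alpha$ has maximal volume. This is automatic for one-dimensional blocks, and Proposition 2 applies to the others. So it means that $E_j=G_\alpha+Za_j$ for $j\in J_\alpha$, with $G_\alpha$ as in condition 1. Conditions 1 and 2 also imply these identities, by comparing measures.

Assume these identities, translate so that $Z=0$, and let $X$ be uniform on $\Omega$. For fixed $j$, the vectors $Xb_{j\alpha}$ are independent. The law of $Xb_{j\alpha}$ is equivalent to Lebesgue measure on $G_\alpha$. This is clear if $\dim V_\alpha=1$. Otherwise $\Omega_\alpha$ is a convex body, and rank-one maps show that its image under $X\mapsto Xb_{j\alpha}$ is all of $G_\alpha$.

A convolution of two or more indicator functions is positive exactly on the sum of the sets of density points. So the law of $Xa_j$ is equivalent to Lebesgue measure on $\sum_\alpha\lambda_{j\alpha}G_\alpha^\circ$. Equality on the left of (4) is therefore equivalent to condition 2. ∎

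## 5. Slicing with exceptional sums

Fix the weights of Theorem C and write $\beta=\beta(n)$. Consider a configuration $\mathcal A=(A_0,\dots,A_n;C)$ of Borel sets of finite measure, with all $|A_i|>0$. Put
$$\mu=\prod|A_i|^{\lambda_i},\qquad q=\mathbb P\Big(\sum\lambda_iY_i\notin C\Big),\qquad\eta(\mathcal A)=\Big(\frac{|C|}\mu-1\Big)_++q^{1/\beta}.$$
We call $q$ the *failure probability*. Up to normalization, $1-q$ is a functional $\Phi$. Hence Steiner symmetrization does not increase $\eta(\mathcal A)$.

For a unit vector $u$, define
$$\iota_u(A)=\int_{u^\perp}\inf_I\big|(A\cap(y+\mathbb Ru))\triangle I\big|\,dy,$$
where $I$ runs over possibly empty intervals in the line. Call a set *solid* if it is fixed by Steiner symmetrization in each coordinate direction.

**Proposition 5.** *With $\eta=\eta(\mathcal A)$, the following hold.*

*(a) $|C|\ge(1-O(q^{1/\beta}))\,\mu$.*

*(b) $\iota_u(A_i)\lesssim\eta|A_i|$ for all $u$ and $i$.*

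*(c) If all $A_i$ are solid, then $|A_0\triangle A_i|\lesssim\sqrt\eta\,(|A_0|+|A_i|)$.*

*Proof.* We use induction on $d$. For (a), take $\tau>q^{1/\beta}$. For (b) and (c), take $\tau>\eta$. We may assume that $\tau$ is small, since otherwise the assertions are trivial. At the end we let $\tau$ decrease to its lower bound.

**The case $d=1$.** Here $\beta=n+1$. We adapt Ruzsa's reduction modulo the diameter [Ru]. Let $L=\sum\lambda_i|A_i|$.

Choose $x_i$ and $x_i'$ independently and uniformly from the lowest and highest $\tau$-fractions of $\lambda_iA_i$. If $k\le n$ summands are frozen, each at its $x_i$ or $x_i'$, the expected failure probability is at most $q/\tau^k$. By Markov's inequality, we can fix the points so that each of these finitely many failure probabilities is $O(\tau^{n+1-k})$.

Translate so that $x_i=0$. Put
$$t_i=x_i',\qquad U_i=\lambda_iA_i\cap[0,t_i),\qquad\ell_i=|U_i|\ge(1-2\tau)\lambda_i|A_i|,\qquad\ell=\min\ell_i .$$
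The sets $t_0+\dots+t_{i-1}+U_i$, for $2\le i\le n$, are disjoint and lie in $C$ up to measure $O(\tau L)$. So $C'=C\cap[0,t_0+t_1)$ satisfies
$$|C|\ge|C'|+\sum_{i\ge2}\ell_i-O(\tau L).$$

Let $\pi$ be reduction modulo $t_1$. Up to measure $O(\tau L)$, the set $C'$ contains $U_0$, $U_0+t_1$ and $U_1$. The set $C'\cup U_0\cup(U_0+t_1)$ has at least one more point than $U_0$ in every residue class that it meets. Thus
$$|C'|\ge\ell_0+|\pi C'|-O(\tau L).$$

The integral of $1_{\pi U_0}*1_{\pi U_1}$ outside $\pi C'$ is $O(\tau^2L^2)$. Applying (T3) with $s=\tau L$ gives
$$|\pi C'|\ge\min(t_1,\ \ell_1+|\pi U_0|)-O(\tau L).$$
If $s$ is too large for (T3), the same bound follows from $|\pi C'|\ge\max(\ell_1,|\pi U_0|)-O(\tau L)$. Altogether,
$$|C|\ge(1-O(\tau))L+\min(t_1-\ell_1,\ |\pi U_0|).$$

We have $|\pi U_0|\ge\ell_0/\lceil t_0/t_1\rceil$, and this is at least $\ell/4$ unless $t_0>\max(t_1,2\ell_0)$. In that case, exchanging the indices $0$ and $1$ makes the last minimum at least $\ell$. By symmetry, for every $i$,
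$$|C|\ge(1-O(\tau))L+\min(t_i-\ell_i,\ \ell/4).$$

Since $L\ge\mu$, this proves (a). If $\tau>\eta$, then $L\le(1+O(\tau))\mu$. Near equality in the arithmetic–geometric mean inequality gives $|A_i|=(1+O(\sqrt\tau))\mu$, which proves (c). It follows that $\ell\gtrsim\mu$, so $t_i-\ell_i\lesssim\tau\mu$. This proves (b).

**The inductive step.** We use the classical transport of marginals, perturbed so as to avoid the exceptional sums. (Transport was applied to restricted sums by Barthe [Ba].) Let $\beta'=\beta-n/2=1+nd/2$ be the exponent in dimension $d-1$.

Write $A^s=\{y:(s,y)\in A\}$. Let $T_i:(0,1)\to\mathbb R$ be the quantile function of the first coordinate of $Y_i$, so that $T_i'(p)=|A_i|/|A_i^{T_i(p)}|$ almost everywhere. On $J=[\tau,1-\tau]$ put
$$\phi(p)=(p(1-p))^{3/4},\qquad\chi_i(p)=p+w_i\phi(p),\qquad s_i=T_i\circ\chi_i,\qquad s=\sum\lambda_is_i,$$
where $w_0=0$ and $|w_i|\le\sqrt\tau$. Then $\frac12\le\chi_i'\le2$, and $\chi_i(J)$ is an interval in $(0,1)$ of length $1-O(\tau)$. Since $\int_J\phi'=0$ and $\phi'\in L^2$, Taylor expansion gives
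$$\int_J\prod_i(\chi_i')^{\lambda_i}\,dp\ge1-O(\tau).\tag{5}$$

Let $\mathcal A_p=(A_0^{s_0(p)},\dots,A_n^{s_n(p)};C^{s(p)})$, with failure probability $q_p$. The map $(p,w_1,\dots,w_n)\mapsto(\chi_0,\dots,\chi_n)$ is injective with Jacobian $\phi^n$. Conditioning on the first coordinates therefore gives $\iint q_p\phi^n\,dp\,dw\le q$.

So we can fix $w$ with $\int_Jq_p\phi^n\le\tau^{\beta'}$. By Hölder's inequality,
$$\int_Jq_p^{1/\beta'}dp\le\tau\Big(\int_0^1\phi^{-2/d}\Big)^{1-1/\beta'}\lesssim\tau .\tag{6}$$

Put $R=|C^s|/\prod|A_i^{s_i}|^{\lambda_i}$ and $H=s'/\prod(s_i')^{\lambda_i}\ge1$. Since $s$ is increasing and $|A_i^{s_i}|s_i'=|A_i|\chi_i'$,
$$\frac{|C|}\mu\ge\frac1\mu\int_J|C^s|s'\,dp=\int_JRH\prod(\chi_i')^{\lambda_i}dp .$$
By the inductive form of (a),
$$RH\ge R\min(H,2)\ge\min(H,2)+(R-1)_+-O(q_p^{1/\beta'}).$$
With (5) and (6), this gives
$$\frac{|C|}\mu\ge1-O(\tau)+\frac12\int_J\big[(R-1)_++\min(H-1,1)\big]dp ,$$
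which proves (a).

Now let $\tau>\eta$, and write $\rho(x,y)=|x-y|/(x+y)$. The last inequality and (6) give
$$\int_J\eta(\mathcal A_p)\,dp\lesssim\tau,\qquad\int_J\rho(s_0',s_i')^2\,dp\lesssim\tau.\tag{7}$$

For (b), rotate so that $u$ is orthogonal to the first axis. By induction,
$$\frac{\iota_u(A_0)}{|A_0|}=\int_0^1\frac{\iota_u(A_0^{T_0(p)})}{|A_0^{T_0(p)}|}\,dp\lesssim\tau .$$
The other indices follow by relabeling.

For (c), the slices are solid. By induction, the measures of $A_0^{s_0}$ and $A_i^{s_i}$ differ in $\rho$ by $O(\sqrt{\eta(\mathcal A_p)})$. The uniform distributions on these slices differ in total variation by the same bound. Use $|A_i^{s_i}|s_i'=|A_i|\chi_i'$, the inequality $\rho(xx',yy')\le\rho(x,y)+\rho(x',y')$, and (7). Integration gives $\rho(|A_0|,|A_i|)\lesssim\sqrt\tau$.

Let $h_i(y)=|\{s:(s,y)\in A_i\}|$. The density $h_i/|A_i|$ is the average over $p\in(0,1)$ of the uniform densities on $A_i^{T_i(p)}$. Replacing this average by the integral over $J$ of the uniform densities on $A_i^{s_i(p)}$ costs $O(\sqrt\tau)$ in $L^1$. Hence
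$$\big\|h_0/|A_0|-h_i/|A_i|\big\|_1\lesssim\sqrt\tau .$$
For solid sets, $|A_0\triangle A_i|=\|h_0-h_i\|_1$. This proves (c). ∎

## 6. Proof of Theorem C

It suffices to estimate the $A_i$. Indeed, suppose that they are all within a small $\varepsilon$ of a convex body $K$ of volume $1$. Proposition 5(a), applied to $A_i\cap K$ and $C\cap K$, gives
$$|C\triangle K|\lesssim\varepsilon+\eta(\mathcal A).\tag{8}$$
For $d=1$ the theorem follows from Proposition 5(b).

Let $d\ge2$ and $D=\inf_{K,x_i}\max_i|A_i\triangle(K+x_i)|$. If the theorem fails, Lemma 1 gives a sequence with
$$0<\varepsilon=D\to0,\qquad\eta(\mathcal A)=o(\varepsilon^2).$$
After translations, $|A_i\triangle K|\le2\varepsilon$. By affine invariance, John's theorem and Blaschke selection, we may assume that $K\to K_\infty$, a convex body with $0$ in its interior.

**Step 1. Outside any fixed neighborhood of $\partial K_\infty$, the set $A_i\triangle K$ has measure $o(\varepsilon)$.**

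Suppose $x\in A_0$ has distance at least $\kappa$ from $K$, and choose a unit vector separating them by that amount. With probability $\gtrsim_\kappa1$, all of $Y_1,\dots,Y_n$ lie in the cap of $K$ of height $\lambda_0\kappa$ in this direction. Then $\lambda_0x+\sum_{i\ge1}\lambda_iY_i\notin K$. This sum has bounded density, so by (8) it lies outside $C$ with probability $\gtrsim_\kappa1$. The set of such $x$ therefore has measure $O_\kappa(q)$. The same holds for each $A_i$.

Next let $U$ be a closed coordinate cube of side $t$ whose concentric triple $3U$ lies in the interior of $K_\infty$. Call a coordinate line through $U$ *bad* if it meets $3U\setminus A_i$ in length greater than $t/2$. In each direction, the bad lines have measure $O(\varepsilon)$. By the Loomis–Whitney inequality, the points of $U$ all of whose coordinate lines are bad have measure $O(\varepsilon^{d/(d-1)})$.

On any other coordinate line $\ell$ through $U$, an interval $I$ either contains $U\cap\ell$ or misses an outer third of $3U\cap\ell$. In both cases
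$$|(U\setminus A_i)\cap\ell|\le2|(A_i\cap\ell)\triangle I|.$$
By Proposition 5(b), $|U\setminus A_i|=o(\varepsilon)$. This completes Step 1.

We now delete sets of measure $O(q)$ and rescale by $1+O(q)$, so that the $A_i$ have measure $1$ and lie in a fixed ball $RB$. We also translate them by $O(\varepsilon)$, adjusting $C$ accordingly, so that their barycenters agree. We still have
$$|A_i\triangle K|\lesssim\varepsilon,\qquad D\ge\varepsilon/2,\qquad\eta(\mathcal A)<\tau$$
for some $\tau=o(\varepsilon^2)$, and Step 1 remains valid.

**Step 2. The functions $(1_{A_i}-1_{A_0})/\varepsilon$ tend to $0$ weakly as measures.**

Take an arbitrary fixed direction as the first axis, and use the notation of Section 5. Let $[\xi,\xi']$ be the projection of $K_\infty$ on that axis, and fix a small $\kappa>0$.

Eventually $T_i([\kappa,1-\kappa])$ lies in a fixed compact interval $I\subset(\xi,\xi')$. By Step 1, there is a constant $M$ such that $|\{s\in I:|A_i^s|<1/M\}|=o(\varepsilon)$. Hence, uniformly for $p<p'$ in $[\kappa,1-\kappa]$,
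$$\int_p^{p'}\min(T_i',M)=\int_{T_i(p)}^{T_i(p')}\min(1,M|A_i^s|)\,ds=T_i(p')-T_i(p)+o(\varepsilon).$$
On this range $\chi_i$ is $O_\kappa(\sqrt\tau)$-close to the identity in $C^1$. So replacing $T_i'$ by $s_i'$ on the left costs $o(\varepsilon)$. Also,
$$|\min(s_i',M)-\min(s_0',M)|\le2M\rho(s_0',s_i').$$
By (7), it follows that $T_i-T_0=v+o(\varepsilon)$ uniformly on $[\kappa,1-\kappa]$, where $v=T_i(\frac12)-T_0(\frac12)$.

Let $\Psi_i$ be the distribution function inverse to $T_i$. Then $\|\Psi_i-\Psi_0\|_\infty\lesssim\varepsilon$. So $\int_0^1|T_i-T_0|=\int|\Psi_i-\Psi_0|\lesssim\varepsilon$, and $v=O(\varepsilon)$. Moreover,
$$\int_0^\kappa|T_i-T_0|\,dp=\int_{-R}^R|\min(\Psi_i,\kappa)-\min(\Psi_0,\kappa)|\,ds .$$
The integrand on the right is $O(\varepsilon)$, and by Step 1 it is $o(\varepsilon)$ at each $s<\xi$. It eventually vanishes beyond the $2\kappa$-quantile of $K_\infty$, which tends to $\xi$ as $\kappa\to0$. The other end is treated in the same way.

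Letting $\kappa\to0$ gives $\int_0^1|T_i-T_0-v|=o(\varepsilon)$. The barycenters agree, so $v=o(\varepsilon)$ and $\int_0^1|T_i-T_0|=o(\varepsilon)$.

The direction was arbitrary, so the Fourier transform of $(1_{A_i}-1_{A_0})/\varepsilon$ tends to zero pointwise. These measures have bounded mass and support, and Step 2 follows.

**Step 3. We have $|A_i\triangle A_0|=o(\varepsilon)$.**

As in [FHT], we cut into cones. Here the masses in a cone need only agree approximately.

Pass to a subsequence along which $\sum_i|1_{A_i}-1_K|/\varepsilon$ converges to a measure $\nu$. By Step 1, $\nu$ is supported on $\partial K_\infty$. Choose $0<r<R$ with $2rB\subset\operatorname{int}K_\infty$. Divide $\mathbb R^d$ into finitely many simplicial cones $\sigma$ with apex $0$, such that any two unit vectors in one cone differ by at most $r/R$. After a generic rotation, $\nu(\partial\sigma)=0$ for every cone.

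Write $A_{i,\sigma}=A_i\cap\sigma$ and $C_\sigma=C\cap\sigma$. By Step 2, $|A_{i,\sigma}|-|A_{0,\sigma}|=o(\varepsilon)$. These measures are bounded below, so
$$\mu_\sigma:=\prod_i|A_{i,\sigma}|^{\lambda_i}=\sum_i\lambda_i|A_{i,\sigma}|-o(\varepsilon^2),\qquad\sum_\sigma\mu_\sigma=1-o(\varepsilon^2).$$
Each cone is convex, so the restricted configuration $\mathcal A_\sigma$ has failure probability $O(q)$. Proposition 5(a) gives $|C_\sigma|\ge\mu_\sigma-o(\varepsilon^2)$. Since $\sum|C_\sigma|\le1+o(\varepsilon^2)$, we conclude that
$$\eta(\mathcal A_\sigma)=o(\varepsilon^2)\quad\text{for every }\sigma.\tag{9}$$

Let $u$ be a unit vector along an edge of $\sigma$. For $A\subset\sigma$, define $P_uA$ by replacing the intersection of $A$ with each ray $\ell\cap\sigma$, $\ell\parallel u$, by the initial segment of the same length. This operation is an $L^1$ contraction.

A line $\ell=y+\mathbb Ru$ with $y\perp u$ that meets $A_{i,\sigma}$ has $|y|\le r$. The segment $y+[-r,0)u$ then lies in $2rB$ and precedes the ray. Let $I$ be any interval in $\ell$.

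- If $I$ meets this segment, then $I\cap\sigma$ is an initial segment of the ray. So $\ell$ contributes at most $2|(A_i\cap\ell)\triangle I|$ to $|A_{i,\sigma}\triangle P_uA_{i,\sigma}|$.
- Otherwise $r\le|(2rB\setminus A_i)\cap\ell|+|(A_i\cap\ell)\triangle I|$, while $\ell$ contributes at most $4R$.

Consequently
$$|A_{i,\sigma}\triangle P_uA_{i,\sigma}|\lesssim\iota_u(A_i)+|2rB\setminus A_i|=o(\varepsilon).$$
Let $P$ be the composition of the $d$ operations $P_u$. By contraction, $|A_{i,\sigma}\triangle PA_{i,\sigma}|=o(\varepsilon)$.

Use linear coordinates in which $\sigma$ is the positive orthant. The $d$ coordinate Steiner symmetrizations turn $A\subset\sigma$ into the solid set
$$A^\#=\{x:(2|x_1|,\dots,2|x_d|)\in PA\},$$
and they do not increase $\eta$. By (9) and Proposition 5(c),
$$|PA_{i,\sigma}\triangle PA_{0,\sigma}|=|A_{i,\sigma}^\#\triangle A_{0,\sigma}^\#|=o(\varepsilon).$$
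Summing over the cones completes Step 3.

**Step 4. Convexity.**

Let $A=\bigcap A_i$, so that $|A|=1-o(\varepsilon)$. Proposition 5(b) and boundedness give $|A_i\triangle(A_i+v)|\lesssim|v|+\tau$ for all $v$. The same bound therefore holds for $A$.

Put $h=\sqrt\tau$ and, for a small constant $\kappa$, define the compact set
$$A'=\{x:|(x+hB)\setminus A|\le\kappa|hB|\}.$$
Averaging over $|v|\le h$ and using Markov's inequality gives $|A\triangle A'|\lesssim h=o(\varepsilon)$.

Let $x_0,\dots,x_n\in A'$. The set of $(v_i)\in(hB)^{n+1}$ with $\sum\lambda_iv_i=0$ has $nd$-dimensional volume comparable to $h^{nd}$. Under its uniform distribution, each $v_i$ has density $O(h^{-d})$. If $\kappa$ is small, then $x_i+v_i\in A$ for all $i$ on at least half of this set.

So $\sum\lambda_iY_i$ has density $\gtrsim h^{nd}$ on $\sum\lambda_iA'$. Hence
$$|\lambda_0A'+(1-\lambda_0)A'|\le\Big|\sum\lambda_iA'\Big|\le|C|+O(qh^{-nd})\le1+O(\tau)\le|A'|+o(\varepsilon).$$
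By (T2), every $A_i$ is within $o(\varepsilon)$ of $\operatorname{conv}A'$. This contradicts $D\ge\varepsilon/2$. Sharpness is proved in Section 8. ∎

## 7. The inequality in Theorem B

We need a lower bound for the densities produced by a rigid block.

**Lemma 6.** *Let the family be rigid, and let $b\in\partial Q$ lie in the relative interior of a face $F$ of dimension $n$. Let $\eta$ be small and $\Delta\le\eta^{\max(2,\beta(n))}$. Suppose that $\delta(\mathbf E)\lesssim\Delta$ and $|E_i\triangle B|\lesssim\sqrt\Delta$ for all $i$. If $X$ is uniform on $\{X:Xa_i\in E_i\text{ for all }i\}$, then $Xb$ has density $\gtrsim\eta^{n(d+1)/2}$ on a subset of $B$ of measure $|B|-O(\eta)$.*

*Proof.* Choose a linear functional $\varphi$ equal to $1$ on $F$, with $|\varphi|<1$ at the vertices outside $\pm F$. Choose a basis $\psi_1,\dots,\psi_{m-1}$ of the functionals vanishing at $b$, such that $\psi_l$ vanishes on $F$ for $l>n$. Put
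$$M(z)=\{w:|w|\le\sqrt\eta,\ |w\cdot z|\le\eta\},\qquad\text{so that}\quad|M(z)|\asymp\frac{\eta^{(d+1)/2}}{|z|+\sqrt\eta}.$$

Let $z$ be uniform on $(1-2\eta)B$. Given $z$, choose independent $w_l$, uniform on $M(z)$ for $l\le n$ and on $B$ for $l>n$. With a small constant $\kappa$, define a random matrix $X'$ by
$$X'a=\varphi(a)z+\kappa\sum_l\psi_l(a)w_l .$$
Given $z$, this matrix is uniform on a subset of the fiber $\{X'b=z\}$ of volume $\gtrsim\eta^{n(d+1)/2}$. By Markov's inequality, it suffices to prove $\mathbb P(X'a_i\notin E_i)\lesssim\eta$ for each $i$.

Suppose $a_i\in F$; the case $a_i\in-F$ is the same. Then $z'=X'a_i$ lies in $z+M(z)\subset B$. If $n=0$, then $z'=z$. Otherwise some $\psi_l(a_i)\ne0$, so the conditional density of $z'$ is $O(1/|M(z)|)$. The relation $z'-z\in M(z)$ implies $z-z'\in2M(z')$ and $|M(z)|\asymp|M(z')|$. Integrating in $z$ shows that $z'$ has bounded density. Hence
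$$\mathbb P(z'\notin E_i)\lesssim\sqrt\Delta\le\eta .$$

Suppose $a_i\notin\pm F$. Then $X'a_i\in(1-c)B$ for a constant $c>0$. Some $\psi_l(a_i)$ is nonzero, so $X'a_i$ has density $O(\eta^{-n(d+1)/2})$. By Lemma 3, $|(1-c)B\setminus E_i|\lesssim\Delta$. The probability is again $O(\eta)$. ∎

We now prove the inequality. Every member of $\mathcal M$ is a maximizer, by Theorem A with all $G_\alpha=K$. Let $\varepsilon>0$ be small and suppose $\delta(\mathbf E)\le\varepsilon^\gamma$. We show that $\operatorname{dist}(\mathbf E,\mathcal M)\lesssim\varepsilon$. Since $\mathcal M$ is closed and the distance is bounded, this proves all of Theorem B except optimality.

**Reduction to sums.** Let $X$ be uniform on the set $\Omega$ of Section 4. By (4), each block has deficit $O(\varepsilon^\gamma)$, and $\mathbb P(Xa_j\notin E_j)\lesssim\varepsilon^\gamma$ for every $j$.

By Proposition 2, after a translation, each block of dimension at least $2$ has a centered ellipsoid $G_\alpha$ of volume $|B|$ with
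$$|E_i\triangle G_\alpha|\lesssim\varepsilon^{\gamma/2}\qquad(i\in J_\alpha).$$
For a one-dimensional block with $J_\alpha=\{i\}$, put $G_\alpha=E_i$.

Fix $j$, and consider only the $k+1$ blocks with $\lambda_{j\alpha}\ne0$. By admissibility, $\sum_\alpha|\lambda_{j\alpha}|=1$. Let $n_{j\alpha}$ be the dimension of the smallest face containing $b_{j\alpha}$. Up to signs, the face of $a_j$ is the join of these faces. Thus
$$n_j=k+\sum_\alpha n_{j\alpha}.$$

Let $\eta$ be small, with $\varepsilon^\gamma\le\eta^{\max(2,\beta(n_j))}$. Apply Lemma 6 in each block of dimension at least $2$, after mapping $G_\alpha$ to $B$. We get sets $A_\alpha\subset G_\alpha$ with $|G_\alpha\setminus A_\alpha|\lesssim\eta$, on which $Xb_{j\alpha}$ has density $\gtrsim\eta^{n_{j\alpha}(d+1)/2}$. For one-dimensional blocks take $A_\alpha=G_\alpha$. Shrink the $A_\alpha$ to have equal measures.

The $Xb_{j\alpha}$ are independent. So independent uniform points $Y_\alpha\in A_\alpha$ satisfy
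$$\mathbb P\Big(\sum_\alpha\lambda_{j\alpha}Y_\alpha\notin E_j\Big)\lesssim\varepsilon^\gamma\eta^{-(n_j-k)(d+1)/2}\le\eta^{\beta(k)}.\tag{10}$$

**A common body.** Write $G\sim G'$ if $G$ is within $O(\varepsilon)$ of a translate of $G'$. Suppose that $n_j\le n_*$ and $k\ge1$. By the definition of $\gamma$, we may take $\eta=\varepsilon^2$ in (10) if $d\ge2$, and $\eta=\varepsilon$ if $d=1$. Theorem C gives a convex body $K_j$ with
$$\operatorname{sgn}(\lambda_{j\alpha})\,G_\alpha\sim K_j\quad\text{whenever }\lambda_{j\alpha}\ne0.\tag{11}$$
The subfamily with $n_j\le n_*$ is connected, so these relations link all the blocks. Hence $G_\alpha\sim\sigma_\alpha K$ for one convex body $K$ of volume $|B|$ and some signs $\sigma_\alpha$. If there is only one block, take $K=G_\alpha$.

We can arrange that $K\in\mathcal K$ and all $\sigma_\alpha=1$.

- In type I, some $G_\alpha$ is a centered ellipsoid, and we take it as $K$.
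- In type II, all $\lambda_{j\alpha}\ge0$, so no signs arise.
- In type III, the subfamily is not contained in $\pm\operatorname{conv}\{\sigma_\alpha e_\alpha\}$. So for one of its members, the numbers $\sigma_\alpha\lambda_{j\alpha}$ take both signs. Then (11) gives $K\sim-K$. After translating $K$, replace it by the dilate of $K\cap(-K)$ of volume $|B|$.

In a one-dimensional block, the translation in $G_\alpha\sim K$ can be absorbed in $Z$. In the other blocks, $G_\alpha$ and $K$ are centered ellipsoids, so their overlap is largest with no translation. Thus we may assume $|G_\alpha\triangle K|\lesssim\varepsilon$ for all $\alpha$.

**The remaining sets.** For arbitrary $j$, use (10) with $\eta=\varepsilon$, and replace $A_\alpha$ by $A_\alpha\cap K$. The sum then always lies in $K$, because either $K$ is symmetric or all the coefficients are nonnegative. Proposition 5(a) gives $|E_j\cap K|\ge|B|-O(\varepsilon)$. For $k=0$ this is immediate from (10). Hence $|E_j\triangle K|\lesssim\varepsilon$ for all $j$. ∎

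## 8. Optimality of the exponents

Let the $G_\alpha$ be convex bodies of volume $|B|$ whose support functions are $C^2$-close to $1$, with $G_\alpha$ a centered ellipsoid if $\dim V_\alpha\ge2$. Define $\Omega$ using $E_i=G_\alpha$ for $i\in J_\alpha$. Then $|\Omega|=\Phi(\mathbf E^*)$. With $H_j=\sum_\alpha\lambda_{j\alpha}G_\alpha$, we claim that
$$|\{X\in\Omega:Xa_j\notin(1-\eta)H_j\}|\lesssim\eta^{\beta(n_j)}.\tag{12}$$

Write $a_j=\sum_v\mu_vv$ as a convex combination of all the vertices of its face, with every $\mu_v>0$. Each $Xv$ lies in a body $G_v=\pm G_\alpha$, and $H_j=\sum\mu_vG_v$. In (12), the point $z=Xa_j$ is confined to a shell of measure $O(\eta)$.

Given $z$, there is a direction in which it is within $O(\eta)$ of the supporting hyperplane of $H_j$. Every $Xv$ then lies in the cap of $G_v$ of height $O(\eta)$ in that direction. This cap has volume $O(\eta^{(d+1)/2})$. Choosing $n_j$ of the vertices that together with $a_j$ are independent proves (12).

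Each construction below has $\operatorname{dist}(\mathbf E,\mathcal M)\gtrsim t$ as $t\downarrow0$.

**The exponent $\beta(n^*)$.** Choose $j$ with $n_j=n^*$. Let $E_j$ be the union of $(1-t)B$ and a distant small ball, and let all other sets equal $B$. By (12), $\delta\lesssim t^{\beta(n^*)}$. The sets in a member of $\mathcal M$ are translates of one another, so the distance is $\gtrsim t$.

**The exponent $2$.** Since $\beta(1)\ge2$, we may assume $n^*=0$. Fix a unit vector $e$. Put $E_j=B\pm te$ when $a_j=\pm a_1$, and $E_j=B$ otherwise. After repetitions are discarded, the family is rigid, and
$$\delta=-\int(k_1-k_1(e))f_1=O(t^2),$$
because $k_1$ is Lipschitz near the sphere. The vectors other than $\pm a_1$ span, so the centers are at distance $\gtrsim t$ from every tuple $(Za_j)_j$. Hence the distance to $\mathcal M$ is $\gtrsim t$.

**The exponent $2\beta(n_*)$, for $d\ge2$ and $n_*\ge1$.** Consider the subfamily with $n_j<n_*$. There are two possibilities.

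- *It is disconnected.* Split the blocks into two nonempty classes that it does not link. Put $G_\alpha=B$ on one class and $G_\alpha=e^{tS}B$ on the other, with $S\ne0$ symmetric and traceless.
- *It has type II, while the whole family has type III.* Then it lies in $\pm\operatorname{conv}\{\sigma_\alpha e_\alpha\}$ for some signs. Put $G_\alpha=\sigma_\alpha G$, where $|G|=|B|$ and the support function of $G$ is proportional to $1+th$. Here $h$ is a fixed nonzero spherical harmonic of degree $3$.

In both cases, the support function of $H_j$ is $1+th_j+O_{C^2}(t^2)$ with $\int h_j=0$. So $|H_j|=|B|+O(t^2)$. If $n_j<n_*$, then $|H_j|=|B|$ exactly. Let $E_j$ be the dilate of $H_j$ of volume $|B|$. By (12) with $\eta=O(t^2)$,
$$\delta\lesssim\sum_{n_j\ge n_*}t^{2\beta(n_j)}\lesssim t^{2\beta(n_*)}.$$
In the first case, $B$ is at distance $\gtrsim t$ from all translates of $e^{tS}B$. In the second, $G$ is at distance $\gtrsim t$ from all translates of $-G$. So the distance to $\mathcal M$ is $\gtrsim t$. This completes the proof of Theorem B.

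Finally, apply the disconnected construction to the basis $e_0,\dots,e_n$ of $\mathbb R^{n+1}$ together with $\sum\lambda_ie_i$. After scaling, it gives sets with $|A_i|=|C|=1$, failure probability $O(t^{2\beta(n)})$, and distance $\gtrsim t$ from translates of a common convex body. This proves the sharpness assertions in Theorem C. ∎
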